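\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\bo}{\mathfrak b}
\newcommand{\m}{\mathfrak m}
\newcommand{\Lf}{\mathfrak L}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\out}{\mathfrak g_{\rm out}}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cp}{\mathbf{CP}^1}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\sP}{\mathsf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\tW}{\widetilde W}
\newcommand{\hW}{\widehat W}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\eu}{\operatorname{eu}}
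\newcommand{\pf}{\noindent{\bf Proof.} }

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{\bf Verlinde Algebra of an Affine Lie Algebra\\ at an Admissible Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We calculate the generic rank of the $\D$-module of coinvariants of admissible
highest weight modules on the moduli of parabolic $G$-bundles, for every simple
Lie algebra, every admissible level and every genus. The part played by
$\mathfrak{osp}(1|2)$ in the theorem of Feigin and Malikov on
$\widehat{\mathfrak{sl}}_2$ is played in general by certain elements of the group
ring of the affine Weyl group. Their coefficients are Euler characteristics and
are determined by a finite system of linear equations.
\end{abstract}

\section{Introduction}

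In this paper we find the dimensions of the spaces of coinvariants of admissible
representations in arbitrary rank and genus. Feigin and Malikov \cite{FM} attached
such a space to a punctured curve, a rank 2 bundle with lines in the fibers over
the punctures, and admissible $\widehat{\mathfrak{sl}}_2$-modules. They proved
that it is finite dimensional for a generic bundle and reduced its dimension to
the case of a sphere with three punctures. The resulting Verlinde algebra is built
from the representation rings of $\mathfrak{osp}(1|2)$ and $\mathfrak{sl}_2$.
We extend all three statements to an arbitrary simple Lie algebra $\g$.

The answer is short enough to be written here; details of the notation are in
sect.~\ref{s:not}. Let $k$ be an admissible level and $\Lambda_k$ the set of
highest weights of modules over the simple affine vertex algebra of level $k$.
Let $\F$ be the free abelian group on the symbols $[\lambda]$,
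$\lambda\in\Lambda_k$. Other weights are given a symbol by the usual rule:
reflection in an integral root changes the sign. Each element of $\Lambda_k$ has
the form $y\cdot\mu$. Here $\mu\in\Lambda_k$ is the highest weight of a finite
dimensional $\g$-module $E_\mu$, and $y$ is an admissible element of the extended
affine Weyl group $\tW$; in particular $y$ is minimal in its coset modulo the
finite Weyl group $W$.

For minimal $y$ define $\chi_y=\sum_w c_{y,w}\,w\in\Z[\tW]$ by the equations
\begin{equation}\label{e:chi}
\sum_w c_{y,w}\sum_{\beta>0,\ w\beta<0}\bar\beta^\vee\otimes ws_\beta=0,
\qquad
\sum_{u\in W}(-1)^{\ell(u)}c_{y,vu}=\delta_{y,v}\quad(v\text{ minimal}).
\end{equation}
The first one is in $\h\otimes\Z[\tW]$, and $\bar\beta$ is the finite part of the
affine root $\beta$. We will show that there is exactly one solution and that it
involves only $w$ with $\ell(w)\le\ell(y)$. It does not depend on the level.

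Call a parabolic bundle {\em very stable} if it has no non-zero nilpotent Higgs
field; this is a generic condition. Put $\nu^*=-w_0\nu$.

\medskip
\noindent{\bf Main Theorem.}
{\em Let $\g$ be simple, $k$ admissible, and
$\lambda_1,\dots,\lambda_n\in\Lambda_k$, $n\ge1$.

{\rm(i)} For any smooth $n$-pointed curve the coinvariants of
$L(\lambda_1)\otimes\dots\otimes L(\lambda_n)$ are the fibers of a holonomic twisted
$\D$-module on the stack of parabolic $G$-bundles. In particular they are finite
dimensional for every bundle. For a very stable bundle their dimension
$r_g(\lambda_1,\dots,\lambda_n)$ depends only on the weights and the genus $g$.

{\rm(ii)} The product $[\lambda]\circ[\lambda']=\sum_\nu r_0(\lambda,\lambda',\nu^*)[\nu]$
makes $\F$ a commutative associative ring with unit $[0]$, and
$r_g(\lambda_1,\dots,\lambda_n)$ is the coefficient of $[0]$ in
\[
[\lambda_1]\circ\dots\circ[\lambda_n]\circ
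\Big(\sum_{\nu\in\Lambda_k}[\nu]\circ[\nu^*]\Big)^{g}.
\]

{\rm(iii)} If $m_\mu(\xi)$ denotes the multiplicity of the weight $\xi$ in $E_\mu$, then
\begin{equation}\label{e:main}
[y\cdot\mu]\circ[\lambda]=\sum_{w,\,\xi}c_{y,w}\,m_\mu(\xi)\,[w\cdot\lambda+\xi].
\end{equation}}

For $y=1$ formula (\ref{e:main}) is the Kac--Walton rule. For $\mathfrak{sl}_2$
and $\ell(y)=r$ the element $\chi_y$ has $2r+1$ terms, which correspond to the
weights of an irreducible $\mathfrak{osp}(1|2)$-module. For $\mathfrak{sl}_3$ at
$k=-3/2$ the ring $\F$ is the representation ring of the alternating group $A_4$,
and the vacuum module has rank $12^{g-1}+4^{g-1}+2\cdot3^{g-1}$.

The main work is in (iii). The calculation for $\mathfrak{sl}_2$ rests on explicit
singular vectors, and we do not use them. Instead we obtain $L(y\cdot0)$ by
integrating the vacuum module over a Schubert cell. Three-point coinvariants then
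become the top de Rham cohomology of a two-point $\D$-module on this cell.
Admissibility of $y$ says precisely that the twisting has non-trivial monodromy
around each boundary divisor. So the other cohomology groups vanish, and only an
Euler characteristic remains to be found.

We now describe the earlier work. The $\mathfrak{sl}_2$ fusion rules were first
found by Awata and Yamada \cite{AY}. The idea that in higher rank they should come
from elements of $\Z[\tW]$ belongs to Furlan, Ganchev and Petkova, who treated
$\mathfrak{sl}_3$ at generic level and at $k+3=3/q$ \cite{FGP}; see \cite{FP} for
$\mathfrak{sl}_4$ at generic level. Arakawa, van Ekeren and Li \cite{AEL} proved
holonomicity over elliptic curves and showed that the vacuum rank there is
$|\Lambda_k|$; see also \cite{SYZ}. This is the value $r_1(0)$ in (ii). Alekseev and
Liu \cite{AL} proved factorization in genus zero for ordinary modules, that is for
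$y=1$. Fusion of ordinary modules was found by Creutzig \cite{C} for simply laced
$\g$, and the corresponding tensor categories are the subject of \cite{LW,KZ}; see
also \cite{McR}. We give a proof of the ordinary rule in all types but claim no
priority for it. To our knowledge, for $\g\ne\mathfrak{sl}_2$ and non-integral $k$
there was no general formula for the three-point numbers or for the ranks in
genus $\ge2$.

Parts (i) and (ii) follow the plan of \cite{FM}, using Arakawa's theorems
\cite{A15,A16}, an argument of Ginzburg \cite{G}, and the sewing of \cite{TUY}. The
two-point $\D$-module is a form of Kashiwara--Tanisaki localization \cite{KT}. The
duality and the Chevalley formula for Chern classes of cells, which we rederive
in~\ref{s:chi}, are modelled on \cite{AMSS}; for affine cells see \cite{FGSX}. The
terms of top length in (\ref{e:chi}) are the equations of Peterson's model for
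the homology of the affine Grassmannian, cf.\ \cite{Lam}.

\section{Notations and known results}\label{s:not}

\subsection{ }
Let $G$ be the simply connected group with Lie algebra $\g=\n_-\oplus\h\oplus\n$.
Let $T$ be its maximal torus, $\bo=\h+\n$, $\bo_-=\h+\n_-$, and let $\sP$,
$\sP^\vee$ be the weight and coweight lattices. The invariant form with
$(\theta,\theta)=2$, $\theta$ being the highest root, identifies $\h$ with $\h^*$. Set
\[
\hg=\g((z))\oplus\C c,\qquad \hat\n=\n+z\g[[z]],\qquad \hat\bo=\h+\hat\n,
\qquad \m=\n_-+z^{-1}\g[z^{-1}].
\]
All $\hg$-modules are smooth of level $k$, where $\kappa=k+h^\vee=p/q$ with $p,q$
coprime and positive. Let $\vartheta=\theta$ if $q$ is prime to the lacing number,
and let $\vartheta$ be the highest short root otherwise. The level is assumed to
be {\em admissible}: $p>\langle\rho,\vartheta^\vee\rangle$.

The irreducible module with highest weight $\lambda\in\h^*$ is $L(\lambda)$, and
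the Weyl module induced from $E_\mu$ is $V(\mu)$. Thus $V(0)$ is the universal and
$L(0)$ the simple affine vertex algebra. For a loop $\gamma$ we write $\gamma M$
for the module $M$ with $a\in\hg$ acting as $\Ad(\gamma^{-1})a$.

\subsection{Admissible weights}\label{s:adm}
Write $\tW=W\ltimes\sP^\vee=\Omega\ltimes\hW$, where $\hW$ is generated by the
simple affine reflections $s_i$ and $\Omega$ consists of the elements of length 0.
The shifted action on weights of level $k$, taken modulo $\delta$, is
$u\cdot\lambda=u(\lambda+\rho)-\rho$, $t_\eta\cdot\lambda=\lambda+\kappa\eta$.
For a real root $\beta$ write $\beta^\vee=\bar\beta^\vee+m(\beta)c$. The root is
{\em integral} for $\lambda$ if
$\langle\lambda+\rho,\bar\beta^\vee\rangle+\kappa m(\beta)\in\Z$. The weight is
{\em regular dominant} if this number is positive for all positive integral
$\beta$. Reflections in the integral roots generate the group $\hW(\lambda)$.

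The set $\Lambda_k$ consists of the regular dominant weights in
$\tW\cdot\sP=\sP+\kappa\sP^\vee$. It is finite, and $\Lambda_k\cap\sP$ is the set of
dominant $\mu$ with $\langle\mu+\rho,\vartheta^\vee\rangle<p$. Call $y\in\tW$
{\em admissible} if
\begin{equation}\label{e:adm}
k\,m(\beta)\notin\Z\quad\text{whenever }\beta>0,\ y\beta<0 .
\end{equation}
Then $\Lambda_k$ is the set of all $y\cdot\mu$ with $y$ admissible and
$\mu\in\Lambda_k\cap\sP$; see \cite{KW} and \cite[sect.~3]{A16}.

For $\nu\in\sP+\kappa\sP^\vee$ put $[\nu]=(-1)^{\ell(w)}[w\cdot\nu]\in\F$ if
$w\cdot\nu\in\Lambda_k$ for some (necessarily unique) $w\in\hW(\nu)$, and $[\nu]=0$
otherwise. The formulas
\[
w[\nu]=[w\cdot\nu],\qquad \ch_\mu[\nu]=\sum_\xi m_\mu(\xi)[\nu+\xi]
\]
define an action of $\tW$ on $\F$ and operators $\ch_\mu$ commuting with it.

\subsection{Results on representations}\label{s:known}
We will use the following facts.

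(A) \cite{A16} A highest weight module is an $L(0)$-module if and only if it is
$L(\lambda)$ with $\lambda\in\Lambda_k$.

(B) \cite{A15} The associated variety
$\operatorname{Specm}L(0)/C_2(L(0))\subset\g^*$ lies in the nilpotent cone.

(C) \cite[sect.~3]{AE} The center of $U(\g)$ has finite dimensional image in the
Zhu algebra of $L(0)$. A module over this algebra on which $\n$ is locally
nilpotent and $\h$ is locally finite is a direct sum of irreducible highest weight
$\g$-modules with highest weights in $\Lambda_k$.

(D) (Linkage, \cite{DGK}.) Here weights are taken with their $\delta$-component. The
category $\mathcal O$ splits according to the orbits $\hW(\lambda)\cdot\lambda$. If
$M$ belongs to one summand, then all weights of $H_*(\m,M)$ lie in the
corresponding orbit, this homology being dual to Ext's into contragredient Verma
modules.

(E) \cite{KW} For $\nu\in\Lambda_k\cap\sP$ one has
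$\ch L(\nu)=\sum(-1)^{\ell(w)}\ch V(w\cdot\nu)$, the sum being over those
$w\in\hW(\nu)$ for which $w\cdot\nu$ is dominant for $\g$.

(F) (Arkhipov's twisting functors, see \cite{A14}.) Let $M_{f_i}$ be the
localization of $M$ with respect to the Chevalley generator $f_i$, and put
$T_iM=\dot s_i(M_{f_i}/M)$. If $\alpha_i$ is not integral for $\lambda$, then $f_i$
is injective on modules with highest weight $\lambda$, and $T_i$ takes them to
modules with highest weight $s_i\cdot\lambda$. Moreover
$T_iL(\lambda)=L(s_i\cdot\lambda)$.

\subsection{Twisting as an integral}
Let $\gamma_i(x)=\exp(xe_i)\dot s_i$. The family of modules $\gamma_i(x)M$ has the
space of sections $M[x]$. The connection
$\partial_x+\gamma_i^{-1}\partial_x\gamma_i=\partial_x-f_i$ commutes with $\hg$. The
Laplace transform $x^jv\mapsto j!\,f_i^{-j-1}v$ identifies its cokernel with
$T_iM$. Iterating, we get for $\gamma(x)=\gamma_{i_1}(x_1)\cdots\gamma_{i_l}(x_l)$
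\begin{equation}\label{e:int}
T_{i_1}\cdots T_{i_l}M=M[x_1,\dots,x_l]\Big/\sum_j\nabla_jM[x_1,\dots,x_l],
\qquad \nabla=d+\gamma^{-1}d\gamma .
\end{equation}
Here $\gamma(x)$ is regarded as an element of the centrally extended loop group.

\section{Construction of the $\D$-module}

\subsection{Localization}\label{s:loc}
Let $C$ be a smooth connected projective curve with distinct points
$P_1,\dots,P_n$. A {\em parabolic bundle} is a $G$-bundle $\E$ with a flag, that is
a Borel subalgebra $\bo_i\subset\ad\E_{P_i}$, at each $P_i$. Choose formal
coordinates $z_i$, and formal trivializations taking $\bo_i$ to $\bo$. The central
extension splits canonically over $\out=\Gamma(C\setminus\{P_i\},\ad\E)$. So for
modules $M_i$ placed at the points $P_i$ there is the space of coinvariants
$(\bigotimes M_i)_{\out}$.

We recall the standard properties of this construction; see \cite[ch.~17, 18]{FB},
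\cite{BD}, \cite[sect.~3]{FM}. Suppose the action of $\hat\bo$ on $M_i$ integrates
to the Iwahori group after a shift by a character, or by a commuting action of $\h$.
Then the sheaves $H_j(\out,\bigotimes M_i\otimes\mathcal O)$ are twisted $\D$-modules
on the stack of parabolic bundles. This means that they are weakly equivariant
$\D$-modules on the $T^n\times\C^*$-torsor given by the flags and the level one
determinant line. For highest weight modules the Sugawara construction extends
the structure on $H_0$ to the directions in which the pointed curve varies.

Placing $V(0)$ at an extra point does not change the $\D$-module $H_0$. If the
bundle is reglued at that point by a family of loops $\gamma(x)$, the connection
is $d+\gamma^{-1}d\gamma$ acting on $V(0)$. A lift of $\gamma$ to the central extension
trivializes the determinant line.

\subsection{Changing the modules}
Let $\overline M$ be the largest quotient of $M$ which is an $L(0)$-module. Let
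$\bM$ be the universal Verma module, induced at level $k$ from the trivial
representation of $\hat\n$. The algebra $S(\h)$ acts on it from the right, and we
denote by $\bM_\nu$ its localization at $\nu\in\h^*$.

\begin{lemma}\label{l:change}
{\rm(i)} If one of the $M_i$ is an $L(0)$-module, then replacing any other $M_j$ by
$\overline{M_j}$ does not change the coinvariants.

{\rm(ii)} $\overline\bM=\bigoplus_{\nu\in\Lambda_k}L(\nu)$. If $\nu\in\Lambda_k$ and
$M$ is either $\bM_\nu$ or a module with highest weight $\nu$, then $\overline M=L(\nu)$.
\end{lemma}

\pf (i) Insert $V(0)$ at a moving point. An invariant functional $\varphi$ and
vectors $v_i\in M_i$ give a section over $C\setminus\{P_i\}$ of the dual of the
bundle with fiber $V(0)$. Its expansion at $P_j$ is
$a\mapsto\varphi(\dots\otimes Y(a,z_j)v_j\otimes\cdots)$, see \cite[ch.~10]{FB}.
The maximal ideal of $V(0)$ is stable under gauge and coordinate changes, so it
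defines a subbundle. The section vanishes on this subbundle near one of the
points, hence near all of them.

(ii) Let $v$ be the generator of $\overline\bM$. Then $U(\g)v$ is a module over the
Zhu algebra. The center acts on $v$ through the Harish-Chandra homomorphism, and
$S(\h)$ is finite over its image, so $\dim S(\h)v<\infty$ by (C). Again by (C),
$v$ is a sum of singular vectors of distinct weights $\nu\in\Lambda_k$. By (A) each
generates $L(\nu)$, and each $\nu$ occurs. The rest follows by localization and
from (A). $\Box$

\section{The spaces of coinvariants}

\subsection{Singular support}\label{s:ss}
Put $M=\bigotimes L(\lambda_i)$, $\lambda_i\in\Lambda_k$. We work over a base in
order to include singular curves later. Let $R$ be a noetherian $\C$-algebra. Let
$\Lf\subset\bigoplus_i\g\otimes R((z_i))$ be an $R$-subalgebra with a splitting of
the central extension, and assume that the $R$-module
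\[
\mathcal T=\operatorname{coker}\Big(\Lf\to\bigoplus_i(\g((z_i))/\hat\bo)\otimes R\Big)
\]
is finitely generated. By the residue pairing, elements of the dual of a geometric
fiber $\mathcal T_x$ are collections of $\g$-valued forms on the punctured disks.
Call such an element nilpotent if all these forms take nilpotent values.

\begin{lemma}\label{l:ss}
For the PBW filtration, $\operatorname{gr}(M\otimes R)_\Lf$ is a quotient of
$S_R(\mathcal T)/J$, where $J$ is a homogeneous ideal whose zeros in each
$\mathcal T_x^*$ are the nilpotent elements. If $\mathcal T^*_x$ has no non-zero
nilpotent element, then the same is true in a neighborhood of $x$, and
$(M\otimes R)_\Lf$ is finitely generated there.
\end{lemma}

\pf Filter $L(\lambda)$ by applying $U_{\le j}(\hg)$ to the highest weight vector.
The graded module is a quotient of $S(\g((z))/\hat\bo)$. Let $\Pi$ be a homogeneous
invariant polynomial of positive degree. By (B), for some power $\Pi^e$, of degree
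$d$ say, the maximal ideal of $V(0)$ contains a vector $a$ of conformal weight $d$
which is congruent to $\Pi^e$ modulo $C_2$. An element of $C_2(V(0))$ of weight $d$
has PBW degree less than $d$. So the modes of $a$, which act on $L(\lambda)$ by zero,
have as symbols the Laurent coefficients of $\omega\mapsto\Pi(\omega(z))^e$. Let $J$
be generated by these, for all $\Pi$ and all points. Passing to coinvariants also
kills the symbols of $\Lf$. This proves the first statement.

Under the hypothesis of the second, some graded piece of $S_R(\mathcal T)/J$ has
zero fiber at $x$. By Nakayama's lemma it vanishes near $x$, and then so do all
higher pieces. $\Box$

\subsection{Finiteness of coinvariants}\label{s:fin}
For $\Lf=\out$ the space $\mathcal T_x^*$ is the cotangent space to the stack of
parabolic bundles. It consists of the {\em Higgs fields}
$\omega\in H^0(C,\ad\E\otimes K_C(\sum P_i))$ with residues in $[\bo_i,\bo_i]$.

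\begin{lemma}[cf.\ \cite{G}]\label{l:cone}
For any smooth chart $U$ of this stack the nilpotent Higgs fields form a cone of
dimension at most $\dim U$ in $T^*U$. Hence very stable bundles form a dense open
substack.
\end{lemma}

\pf A nilpotent $\omega$ takes values in the nilradical of some Borel reduction of
$\E$: this holds at the generic point of $C$, and the reduction extends. Fix the
relative positions of this reduction and the flags $\bo_i$. Bundles with a
reduction and flags in these positions form a smooth stack, representable over
ours, with countably many components. Its tangent space is $H^1$ of a subsheaf of
the bundle of Borel subalgebras. As $\omega$ is orthogonal to that subsheaf, it
annihilates the image of the tangent space. For a map $U'\to U$ of smooth
varieties, the covectors annihilating the image of some tangent space form an
isotropic set. This gives the bound. A cone of dimension at most $\dim U$ meets the
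generic fiber only at zero. $\Box$

\medskip
\noindent{\bf Proof of Main Theorem (i).} By Lemma \ref{l:ss} the PBW filtration is
a good filtration of the $\D$-module of coinvariants, and the singular support
lies in the nilpotent cone. By Lemma \ref{l:cone} the $\D$-module is holonomic, so
all its fibers are finite dimensional. Now let the pointed curve vary as well. The
total stack is smooth and irreducible. Over its very stable locus our sheaf is
$\mathcal O$-coherent by Lemma \ref{l:ss}. Being a twisted $\D$-module, it is
locally free there. $\Box$

\medskip
By Lemma \ref{l:change} we may replace $L(0)$ by $V(0)$. Further, the highest weight
vector of $L(\nu^*)$ placed at $\infty\in\cp$ with the flag $\bo_-$ has
$\h$-weight $-\nu$. Replacing this module by a Verma module, we find that the
two-point coinvariants are $H_0(\m,L(\lambda))_\nu$. Thus
\begin{equation}\label{e:unit}
r_g(\lambda_1,\dots,\lambda_n,0)=r_g(\lambda_1,\dots,\lambda_n),\qquad
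r_0(\lambda,\nu^*)=\delta_{\lambda,\nu}.
\end{equation}

\subsection{Bundles on $\cp$ and the elements $\chi_y$}\label{s:chi}

\subsubsection{ }\label{s:strata}
Let $\mathcal B$ be the stack of bundles on $\cp$ with flags at $0$ and $\infty$.
Its base point is the trivial bundle with the flags $\bo$ and $\bo_-$. By the
Birkhoff decomposition every point is obtained from the base point by regluing at
$0$ with a unique $w\in\hW$, which we call its {\em type}. Points of type $w$ form a
stratum of codimension $\ell(w)$.

Fix a bound $l$. Take the open union of the strata with $\ell(w)\le l$, and add a
trivialization of high finite order at $\infty$ taking the flag to $\bo_-$. We get
a smooth variety $S$, a finite dimensional model of Kashiwara's flag scheme
\cite{KT}. A connected solvable group acts on $S$. Its orbits are the strata
$S_w$, and they are affine spaces because the stabilizers are connected and contain
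a maximal torus. The flag at $0$ defines line bundles $\mathcal L_\xi$ on $S$,
$\xi\in\sP$.

For a word $s_{i_1}\cdots s_{i_r}$ let $Y$ be its Bott--Samelson variety. It
parametrizes chains of modifications of a bundle with a flag at one point. Its open
cell $Y^\circ=\C^r$ is parametrized by $\gamma(x)$. The complement is a normal
crossing divisor $\bigcup D_j$, where $D_j$ is the Bott--Samelson variety of the
word with the $j$-th letter deleted. Put
$\beta_j=s_{i_r}\cdots s_{i_{j+1}}\alpha_{i_j}$. If the word is a reduced expression
of $w$, these are the positive roots made negative by $w$, and deleting the $j$-th
letter gives $ws_{\beta_j}$. The line bundle attached to an affine weight $\Lambda$ is
\begin{equation}\label{e:bs}
\mathcal O_Y\Big(\sum_j\langle\Lambda,\beta_j^\vee\rangle D_j\Big),
\end{equation}
up to an overall sign convention \cite{Ku}. The coefficients are
$\langle\xi,\bar\beta_j^\vee\rangle$ for a weight $\xi$ of level zero, and
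$m(\beta_j)$ for the determinant line.

\subsubsection{ }\label{s:Z}
Let $y\in\hW$ be minimal in $yW$, of length $l$, and let $Y$ correspond to a
reduced word for $y$. For $a\in G$ give the base point the flag $\Ad(a)\bo$ at
$z=1$, and perform the modifications there. Forgetting the flag at $1$, we get a
map $f:Y\to\mathcal B$. Call a map from a Bott--Samelson variety {\em transversal} if
its restriction to each $D_J=\bigcap_{j\in J}D_j$, including $D_\emptyset=Y$, is
transversal to all strata.

\begin{lemma}\label{l:tr}
For generic $a$ the map $f$ is transversal.
\end{lemma}

\pf Consider chains of bundles with flags at $0,1,\infty$ in which the $j$-th step
is the identity for $j\in J$, and a non-trivial modification of type $s_{i_j}$ at $1$
otherwise. The projection to either end of the chain is an iterated
$\C$-fibration, hence smooth. The map from $G$ to bundles with three flags is
smooth too. So $G\times D_J^\circ\to\mathcal B$ is smooth, $D_J^\circ$ being the open
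cell of $D_J$. The preimages of the strata are therefore smooth of the expected
codimension. Apply generic smoothness to their projections to $G$. $\Box$

\medskip
Fix a generic $a$. The image of $f$ meets only strata with $\ell(w)\le l$, and the
family is trivialized near $\infty$, so $f$ lifts to $S$. Put
$Z_{y,w}=Y^\circ\cap f^{-1}(S_w)$. Write $\eu$ for the Euler characteristic.

\begin{proposition}\label{p:chi}
The system (\ref{e:chi}) has a unique finitely supported solution. For $y\in\hW$ it is
\[
c_{y,w}=(-1)^{\ell(y)-\ell(w)}\eu(Z_{y,w}),
\]
and $\chi_{\pi y}=\pi\chi_y$ for $\pi\in\Omega$.
\end{proposition}

\pf The system splits according to the cosets $\pi\hW$ and is compatible with left
multiplication by $\Omega$. So we work in $\hW$.

{\em Uniqueness.} Let $\sum a_ww$ be a non-zero solution of the homogeneous system,
and $r$ the largest length occurring in it. Consider the combination
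$A=\sum_{\ell(w)=r}a_w[X_w]$ of Schubert classes of the affine flag variety $Fl$.
By the first equation and Chevalley's formula, $A$ is killed by the first Chern
classes of all line bundles of level zero. By the second, $a_w=0$ for minimal $w$ of
length $r$, so $A$ has zero image in the affine Grassmannian $Gr$. By Leray--Hirsch
these Chern classes generate $H^*(Fl,\Q)$ over $H^*(Gr,\Q)$. Hence $A=0$, a
contradiction.

{\em The second equation.} The union of the $Z_{y,vu}$, $u\in W$, is the locus in
$Y^\circ$ where the bundle has type $vW$ after the flag at $0$ is forgotten. It is
stable under the maximal torus which fixes $\bo_-$ and $\Ad(a)\bo$. This torus has
one fixed point on $Y^\circ$, and that point has type $yW$. So
$\sum_u\eu(Z_{y,vu})=\delta_{y,v}$.

{\em The first equation.} Let $\sigma_w=c(TS)^{-1}\cap c_{SM}(S_w)\in H^*(S,\Q)$,
where $c_{SM}$ is the Chern--Schwartz--MacPherson class. The term of lowest degree in
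$\sigma_w$ is the class of the closure of $S_w$, so these classes form a basis. Let
$\tau_w\in H_*(S,\Q)$ be the dual basis.

Sch\"urmann's theorem \cite[Theorem 1.4]{S} says that the classes
$c(T)^{-1}\cap c_{SM}$ commute with non-characteristic pull-back, in particular with
pull-back by maps transversal to a Whitney stratification. For a transversal map
$f':Y'\to S$ set
\[
\tau(Y')=f'_*\Big(c(TY')\prod_j(1+D_j)^{-1}\cap[Y']\Big)
=\sum_J(-1)^{|J|}f'_*\big(c(TD_J)\cap[D_J]\big).
\]
Applying the theorem to each $D_J$ and taking degrees, we get
\begin{equation}\label{e:tau}
\tau(Y')=\sum_w\eu\big(Y'^\circ\cap f'^{-1}(S_w)\big)\,\tau_w .
\end{equation}

First let $Y'$ correspond to any word of length at most $l$, with product $w$, and
perform the modifications at $0$. The map to $Fl$ is equivariant for the Iwahori
group, whose orbits are transversal to the Birkhoff strata. So $f'$ is transversal.
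The torus $T$ preserves types and has one fixed point on $Y'^\circ$, of type $w$.
Hence $\tau(Y')=\tau_w$, whether or not the word is reduced. By adjunction, multiplying
the class under $f'_*$ by $D_j$ gives the same class for $D_j$. Thus (\ref{e:bs})
yields
\[
c_1(\mathcal L_\xi)\cap\tau_w=\pm\sum_{\beta>0,\ w\beta<0}
\langle\xi,\bar\beta^\vee\rangle\,\tau_{ws_\beta}.
\]

Now take $Y'=Y$, with the modifications at $1$. Nothing changes near $0$, so
$f^*\mathcal L_\xi$ is trivial and $c_1(\mathcal L_\xi)\cap\tau(Y)=0$. By
(\ref{e:tau}) this is the first equation for the numbers $\eu(Z_{y,w})$. The signs do
not affect it, because $\ell(w)-\ell(ws_\beta)$ is always odd. $\Box$

\subsection{Calculation of the fusion algebra}\label{s:fus}

\subsubsection{Two modules on a sphere}
Let $\lambda,\nu\in\Lambda_k$. Denote by $\langle x,\nu\rangle$ the coefficient of
$[\nu]$ in $x\in\F$.

\begin{lemma}\label{l:hom}
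For $w\in\hW$ the weight space $H_j(\m,\dot wL(\lambda))_\nu$ is finite dimensional
and vanishes for $j>\ell(w)$. Moreover
\[
\sum_j(-1)^j\dim H_j(\m,\dot wL(\lambda))_\nu=(-1)^{\ell(w)}\langle w[\lambda],\nu\rangle .
\]
\end{lemma}

\pf Let $w=1$. The only regular dominant weight in $\hW(\lambda)\cdot\lambda$ is
$\lambda$, and it occurs in the standard complex only once, in degree 0. So the
claim follows from (D).

Now let $w=w's_i$ with $\ell(w)=\ell(w')+1$. If $\alpha_i$ is integral for $\lambda$,
then $L(\lambda)$ is integrable over the $i$-th $\mathfrak{sl}_2$, and
$\dot s_iL(\lambda)\cong L(\lambda)$. The homology is the same as for $w'$, while
$w[\lambda]=-w'[\lambda]$.

If $\alpha_i$ is not integral, then $s_i\cdot\lambda\in\Lambda_k$. By (F),
$\dot s_iL(\lambda)\cong L_{f_i}/L$ with $L=L(s_i\cdot\lambda)$. Since $w'\alpha_i>0$,
the element $\Ad(\dot w')f_i$ lies in $\m$, so it acts by zero on
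$H_*(\m,\dot w'L_{f_i})$. On the standard complex it acts as the sum of an invertible
operator and a commuting locally nilpotent one, hence invertibly. So this homology
vanishes, and
\[
H_j(\m,\dot wL(\lambda))\cong H_{j-1}(\m,\dot w'L(s_i\cdot\lambda)).
\]
In both cases induction on the length completes the proof. $\Box$

\medskip
Place $L(\lambda)$ at $0$ and $\bM_{\nu^*}$ at $\infty$. Let $\mathcal K$ be the
standard complex of $\out$ with these coefficients over $S$, and $\cH_j$ its homology
sheaves. They are twisted $\D$-modules coming from $\mathcal B$. The terms of
$\mathcal K$ are $\mathcal O$-flat. By Shapiro's lemma its fiber at a point of $S_w$
has homology $H_*(\m,\dot wL(\lambda))_\nu$.

\begin{lemma}\label{l:perv}
$\cH_j=0$ for $j>0$. The module $\cH_0$ is regular holonomic and smooth along the
strata, and its derived fiber on $S_w$ is $H_*(\m,\dot wL(\lambda))_\nu$.
\end{lemma}

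\pf Suppose the first statement is false. Choose a stratum $\iota:S_w\to S$ which is
open in the union of the supports of the $\cH_j$, $j>0$, and a point $x\in S_w$. By
equivariance the sheaves $L_r\iota^*\cH_j$ are flat over $S_w$, so their fibers at $x$
are the groups $\operatorname{Tor}_r(\cH_j,\C_x)$. These vanish for $r>\ell(w)$. For
$j>0$, Kashiwara's lemma shows that they also vanish for $r<\ell(w)$, and that they
are non-zero for $r=\ell(w)$ if $\cH_j\neq0$ near $x$. In the spectral sequence
\[
\operatorname{Tor}_r(\cH_j,\C_x)\Longrightarrow H_{r+j}(\mathcal K\otimes\C_x)
\]
no differential enters or leaves such a term. We get homology in degree
$\ell(w)+j$, contrary to Lemma \ref{l:hom}.

So the derived fibers of $\cH_0$ are as stated, and they are finite dimensional.
Thus each $L_r\iota^*\cH_0$ has finite rank. By equivariance, on the torus torsor over
$S_w$ it is a connection $d+\sum A_i\,d\log t_i$ with constant matrices $A_i$, which is
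regular. Regular holonomicity of $\cH_0$ follows by induction on the strata from the
usual triangles for a closed subset and its complement. $\Box$

\subsubsection{Multiplication by $[y\cdot0]$}

\begin{proposition}\label{p:y}
If $y\in\hW$ is admissible and $\lambda\in\Lambda_k$, then
$[y\cdot0]\circ[\lambda]=\chi_y[\lambda]$.
\end{proposition}

\pf Keep the notation of \ref{s:Z}, with $y=s_{i_1}\cdots s_{i_l}$. For generic $a$
the trivial bundle with the flags $\bo,\Ad(a)\bo,\bo_-$ at $0,1,\infty$ is very stable.
By (\ref{e:adm}) and (F), $T_{i_1}\cdots T_{i_l}V(0)$ is a module with highest weight
$y\cdot0$. By Lemma \ref{l:change} we may calculate $r_0(y\cdot0,\lambda,\nu^*)$ with
this module at $1$, $L(\lambda)$ at $0$ and $\bM_{\nu^*}$ at $\infty$. Taking
coinvariants commutes with taking the quotient (\ref{e:int}). Hence by \ref{s:loc}
\[
r_0(y\cdot0,\lambda,\nu^*)=\dim\cN\Big/\sum_j\nabla_j\cN,
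\qquad \cN=f^*\cH_0|_{Y^\circ}.
\]
Here the $T$-torsors at $0$ and $\infty$ are trivial on the whole of $Y$, and the
determinant line is trivialized on $Y^\circ$ by $\gamma$.

By Lemmas \ref{l:tr} and \ref{l:perv}, $f$ is non-characteristic for $\cH_0$. So $\cN$
is regular holonomic and has the same derived fibers as $\cH_0$. The number we want
is $\dim H^0(Y^\circ,\mathcal P)$, where $\mathcal P$ is the de Rham complex of $\cN$,
a perverse sheaf.

We claim that the extensions $\jmath_!\mathcal P$ and $R\jmath_*\mathcal P$ to $Y$
coincide. Near a point of $D_J^\circ$ choose equations $t_j$ of $D_j$, $j\in J$, and a
trivialization of the determinant line. In this trivialization $f^*\cH_0$ has a de
Rham complex $\mathcal P'$, defined also on the boundary and constructible for the
strata $f^{-1}(S_w)$. By transversality $(t_j)_{j\in J}$ is a stratified submersion.
By Thom's isotopy lemma $\mathcal P'$ is then locally a pull-back from $D_J$. By
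(\ref{e:bs}), $\mathcal P$ is the tensor product of $\mathcal P'$ and the local system
of $\prod_{j\in J}t_j^{\pm km(\beta_j)}$. By (\ref{e:adm}) no exponent is an integer.
A non-trivial local system of rank one on a punctured disk has no cohomology, so the
claim follows from the K\"unneth formula.

Thus $H^*(Y^\circ,\mathcal P)=H_c^*(Y^\circ,\mathcal P)$. As $Y^\circ$ is affine, Artin's
vanishing theorem shows that both are concentrated in degree 0. So the dimension of
$H^0$ equals the Euler characteristic. The Euler characteristic of a stalk of
$\mathcal P$ is $(-1)^l$ times that of the derived fiber of $\cN$. Lemma \ref{l:hom}
and Proposition \ref{p:chi} now give
\[
r_0(y\cdot0,\lambda,\nu^*)
=\sum_w(-1)^{l-\ell(w)}\eu(Z_{y,w})\,\langle w[\lambda],\nu\rangle
=\langle\chi_y[\lambda],\nu\rangle.\quad\Box
\]

\begin{lemma}\label{l:pi}
$[\lambda']\circ\pi[\lambda]=\pi([\lambda']\circ[\lambda])$ for $\pi\in\Omega$.
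\end{lemma}

\pf Represent $\pi$ by an element $\dot\pi$ of $G_{\rm ad}(\C[z^{\pm1}])$ normalizing
$\h$. It acts on $\g\otimes\C[z^{\pm1},(z-1)^{-1}]$ and preserves the Iwahori
subalgebras at $0$ and $\infty$. It turns $L(\lambda)$ at $0$ into $L(\pi\cdot\lambda)$,
and $L(\nu^*)$ at $\infty$ into $L((\pi\cdot\nu)^*)$. At $1$ it is regular, so it only
moves the flag. Hence
$r_0(\lambda',\lambda,\nu^*)=r_0(\lambda',\pi\cdot\lambda,(\pi\cdot\nu)^*)$. $\Box$

\subsubsection{Ordinary modules}
Call a module {\em restricted} if it is a sum of finite dimensional generalized
$L_0$-eigenspaces, with spectrum bounded below. Write $N'$ for the contragredient
vertex algebra module. Let $\mathcal C$ be the category of finitely generated
restricted modules; these are the $C_1$-cofinite grading-restricted generalized
$V(0)$-modules. The next two theorems are used only in Proposition \ref{p:ord}, which
for simply laced $\g$ is already in \cite{C}.

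(G) (Huang \cite{H}.) $\mathcal C$ is braided monoidal, with unit $V(0)$ and with
product $\boxtimes$ representing intertwining operators. The image of an intertwining
operator from two $C_1$-cofinite modules is $C_1$-cofinite \cite{Mi}. So for any
restricted $N$ the space $\Hom(M_1\boxtimes M_2,N)$ is dual to the coinvariants of
$M_1\otimes M_2\otimes N'$ at three points of $\cp$.

(H) (Etingof--Penneys \cite[Theorem 1.1]{EP}.) Consider an additive, idempotent
complete braided category with finite dimensional Hom's and
$\operatorname{End}(\mathbf 1)=\C$. An indecomposable object $X$ is rigid if
$\mathbf 1$ is a direct summand of some $Y\otimes X$ and
$\dim\operatorname{End}(X^{\otimes r})<r!$ for some $r$.

\begin{proposition}\label{p:ord}
$[\mu]\circ[\lambda]=\ch_\mu[\lambda]$ for $\mu,\lambda\in\Lambda_k\cap\sP$.
\end{proposition}

\pf The weight $\lambda$ is maximal in its orbit, so by (D) the module $V(\lambda)$ is
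projective among restricted modules. We first use (H) to show that $V(\mu)$ is rigid.

{\em The unit is a summand of $X=V(\mu^*)\boxtimes V(\mu)$.} Let $\sigma=w\cdot0$ be
dominant for $\g$, where $1\ne w\in\hW(0)$. Then $\sigma+\rho=v\rho+p\eta$, with $v\in W$
and $\eta\ne0$ in the lattice spanned by the simply laced root system $W\vartheta$.
Such an $\eta$ pairs to at least 2 with some conjugate of $\vartheta^\vee$. Since
$\sigma+\rho$ and $\vartheta^\vee$ are dominant, this gives
\[
\langle\sigma,\vartheta^\vee\rangle\ge2p-2\langle\rho,\vartheta^\vee\rangle
>\langle\mu+\mu^*,\vartheta^\vee\rangle .
\]
So $E_\sigma$ does not occur in $F=E_{\mu^*}\otimes E_\mu$.

Put $\mathfrak u=z^{-1}\g[z^{-1}]$. By (G) and Frobenius reciprocity $\Hom(X,N)$ is dual
to $H_0(\mathfrak u,F\otimes N')_\g$, where $\mathfrak u$ acts on $F$ by evaluation at
two points. Let $K=V(0)'/L(0)$. By (D), $H_*(\mathfrak u,K)$ contains only modules
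$E_\sigma$ as above. Filter the standard complex of $F\otimes K$ by the degree in
$\Lambda\mathfrak u\otimes K$. The first page of the spectral sequence for
$H_*(\mathfrak u,F\otimes K)_\g$ is $(F\otimes H_*(\mathfrak u,K))_\g=0$. Therefore
$\Hom(X,V(0))\to\Hom(X,L(0))$ is bijective. Its target is non-zero by (\ref{e:unit})
and Lemma \ref{l:change}. So $X$ surjects onto $V(0)$, and the surjection splits.

{\em Growth.} Put $t(M)=M/\mathfrak uM$. The multiplicity of $E_\sigma^*$ in $t(M)$ is
$\dim\Hom(M,V(\sigma)')$. Modulo the functions vanishing at the third point,
$M_1\otimes M_2$ is spanned by a lift of $t(M_1)\otimes t(M_2)$, by induction on the
conformal weight. So (G) shows that $t(V(\mu)^{\boxtimes r})$ is a quotient of the
$\g$-module $E_\mu^{\otimes r}$. On $t(M)$ the operator $L_0$ is the Casimir divided by
$2\kappa$. Hence $V(\mu)^{\boxtimes r}$ is generated over $\mathfrak u$ by at most
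$(\dim E_\mu)^r$ vectors, of conformal weights between $0$ and $br^2$ for a constant
$b$. The part of $U(\mathfrak u)$ of degree at most $br^2$ has dimension $e^{O(r)}$. So
$\dim\operatorname{End}(V(\mu)^{\boxtimes r})\le e^{O(r)}$, and (H) applies.

{\em Multiplicities.} Let $V^\dagger$ be the dual of $V(\mu)$ and put
$X_1=V(\mu)\boxtimes V(\lambda)$. The functor
$\Hom(X_1,-)=\Hom(V(\lambda),V^\dagger\boxtimes-)$ preserves surjections in
$\mathcal C$. As $X_1$ is finitely generated, $\Hom(X_1,-)$ is exact on all restricted
modules. It kills those whose conformal weights are all large. So
$\dim\Hom(X_1,N)$ is an additive function of the character of $N$ in bounded degrees.
By Frobenius reciprocity $\dim\Hom(X_1,V(\sigma^*)')=[E_\mu\otimes E_\lambda:E_\sigma]$.
Now Lemma \ref{l:change} and (E) give, for $\nu\in\Lambda_k\cap\sP$,
\[
r_0(\mu,\lambda,\nu^*)=\dim\Hom(X_1,L(\nu))
=\sum_w(-1)^{\ell(w)}[E_\mu\otimes E_\lambda:E_{w\cdot\nu}].
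\]
By Weyl's character formula this is $\langle\ch_\mu[\lambda],\nu\rangle$. For
$\nu\notin\sP$ the coinvariants vanish, being a quotient of the weight space
$(E_\mu\otimes L(\lambda))_\nu$. $\Box$

\subsubsection{Proof of Main Theorem (iii)}
We use associativity, which is proved in \ref{s:deg} independently of \ref{s:chi} and
\ref{s:fus}. By Proposition \ref{p:y} and Lemma \ref{l:pi}, multiplication by
$[y\cdot0]$ is the operator $\chi_y$ for every admissible $y\in\tW$. If $\sigma\in\sP$,
then $u[\sigma]=(-1)^{\ell(u)}[\sigma]$ for $u\in W$. So the second equation in
(\ref{e:chi}) gives $\chi_y[\sigma]=[y\cdot\sigma]$. In particular
$[y\cdot\mu]=[y\cdot0]\circ[\mu]$. Write $\lambda=y'\cdot\mu'$. By Proposition \ref{p:ord},
\[
[\mu]\circ[\lambda]=[y'\cdot0]\circ[\mu]\circ[\mu']
=\chi_{y'}\ch_\mu[\mu']=\ch_\mu\chi_{y'}[\mu']=\ch_\mu[\lambda].
\]
Hence multiplication by $[y\cdot\mu]$ is $\chi_y\ch_\mu$, which is (\ref{e:main}). $\Box$

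\subsection{Quadratic degeneration}\label{s:deg}

\begin{proposition}\label{p:deg}
For non-empty lists $\vec\lambda,\vec\lambda'$ of elements of $\Lambda_k$,
\[
r_{g+1}(\vec\lambda)=\sum_{\nu\in\Lambda_k}r_g(\vec\lambda,\nu,\nu^*),\qquad
r_{g+g'}(\vec\lambda,\vec\lambda')=\sum_{\nu\in\Lambda_k}
r_g(\vec\lambda,\nu)\,r_{g'}(\nu^*,\vec\lambda').
\]
\end{proposition}

\pf We degenerate the bundle together with the curve. Let $C$ be connected of genus
$g$ in the first case, and a disjoint union of curves of genera $g,g'$ in the second.
It carries the points $P_i$, with the tensor product $M$ of the given modules, and two
more points $Q_\pm$, one on each component in the second case. Let $\E$ be very stable
with respect to all these points. Trivialize it over the affine curve
$C\setminus\{P_i\}$ so that the flags at $Q_+,Q_-$ are $\bo,\bo_-$. Let $B_\nu$ be the
space of coinvariants of $M\otimes L(\nu)\otimes L(\nu^*)$. The right hand side of the
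formula to be proved is $r=\sum_\nu\dim B_\nu$.

(i) {\em The family.} Let $R=\C[[s]]$ and let $N$ be twice the Coxeter number. Identify
$Q_+$ with $Q_-$ and smooth the node by $z_+z_-=s^N$. This gives a projective curve $C_R$
with smooth generic fiber. Glue the bundle across the node by $s^{2\rho^\vee}\in T$.

Explicitly, for $x\in\g$ of weight $\alpha$ give $xz^j$ the degree
$d=Nj+\langle\alpha,2\rho^\vee\rangle$. It is positive on $\hat\n$, zero on $\h$ and
negative on $\m$. Let $\mathcal A$ be the sheaf which is $\ad\E[[s]]$ away from the node,
and whose sections near the node have expansions at $Q_\pm$ that are infinite
$R$-linear combinations of the pairs
\begin{equation}\label{e:pairs}
(xz_+^j,\ s^dxz_-^{-j})\quad(d\ge0),\qquad (s^{-d}xz_+^j,\ xz_-^{-j})\quad(d<0).
\end{equation}
At the node each root component of $\mathcal A$ is generated by two of these pairs, and
it becomes invertible when $s$ is inverted. So $\mathcal A$ is a coherent $R$-flat sheaf
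of Lie algebras, algebraic by Grothendieck's existence theorem. The same gluing in all
representations of $G$ defines a $G$-bundle on the generic fiber, and $\mathcal A$
restricts to its adjoint bundle.

Put $\Lf=\Gamma(C_R\setminus\{P_i\},\mathcal A)$. For pairs (\ref{e:pairs}) the residues
of the cocycle $(da,b)$ at $Q_+$ and $Q_-$ cancel. So our trivialization splits the central
extension over $\Lf$, and the $R$-module $H=(M\otimes R)_\Lf$ is defined.

(ii) {\em The special fiber.} By (\ref{e:pairs}), $\Lf_0=\Lf/s\Lf$ consists of the
$\g$-valued functions on $C\setminus\{P_i\}$ whose values at $Q_+,Q_-$ lie in $\bo,\bo_-$
and have the same $\h$-component. Let $\Lf_{00}$ be the ideal on which this component
vanishes. By Frobenius reciprocity $M_{\Lf_{00}}$ is the space of coinvariants of
$M\otimes\bM\otimes\bM$. By Lemma \ref{l:change} it is the direct sum over
$\nu,\nu'\in\Lambda_k$ of the coinvariants of $M\otimes L(\nu)\otimes L(\nu'^*)$. The
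quotient $\Lf_0/\Lf_{00}=\h$ acts on such a summand by the weight $\nu'-\nu$. Hence
\begin{equation}\label{e:special}
H/sH\cong\bigoplus_\nu B_\nu ,
\end{equation}
the map being tensor multiplication by the highest weight vectors.

(iii) {\em Finiteness.} The module $\mathcal T$ of \ref{s:ss} is $H^1$ of a coherent sheaf on
$C_R$, so it is finitely generated. An element of its dual fiber at $s=0$ annihilates
$\Lf_{00}$. It is therefore a form on $C$ with simple poles, with residues in
$[\bo_i,\bo_i]$ at $P_i$ and in $\bo,\bo_-$ at $Q_+,Q_-$. If it is nilpotent near the $P_i$,
it is nilpotent everywhere, and the last two residues lie in $\n,\n_-$. It is then a
nilpotent Higgs field of $\E$, hence zero. By Lemma \ref{l:ss}, $H$ is finitely generated
and the bundle on the generic fiber is very stable. So the rank of $H$ is the left hand
side of our formula. By (\ref{e:special}) it is at most $r$.

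(iv) {\em Sewing.} Grade $L(\nu)=\bigoplus_{e\ge0}L_e$ so that an element of degree $d$ maps
$L_e$ to $L_{e-d}$ and $L_0$ is the highest weight line. The spaces $L_e$ are finite
dimensional. The module at $Q_-$ is the graded dual $\bigoplus L_e^*$, with $xz_-^{-j}$
acting as minus the transpose of $xz_+^j$. Let $I_e\in L_e\otimes L_e^*$ be the canonical
element. Then $I=\sum_es^eI_e$ is killed by all pairs (\ref{e:pairs}). So for
$\varphi\in B_\nu^*$ the map $v\mapsto\varphi(v\otimes I)$ extends to an $\Lf$-invariant
$R$-linear functional on $M\otimes R$. Letting $\varphi$ run through bases of all the
$B_\nu^*$, we obtain a map $H\to R^r$. Modulo $s$ it is the isomorphism (\ref{e:special}).
By Nakayama's lemma it is surjective, so the rank of $H$ is at least $r$. $\Box$

\medskip
\noindent{\bf Proof of Main Theorem (ii).} The numbers $r_g$ are symmetric in their
arguments. The second formula for four points in genus 0 therefore gives associativity,
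and (\ref{e:unit}) gives the unit. By induction on $n$, the second formula shows that
$r_0(\lambda_1,\dots,\lambda_n,\nu^*)$ is the coefficient of $[\nu]$ in
$[\lambda_1]\circ\dots\circ[\lambda_n]$. Take $\nu=0$ and apply the first formula $g$
times. $\Box$

\subsection{Examples}
(i) For $\mathfrak{sl}_2$, the sum of the two elements of $\hW$ of a given positive length
satisfies the first equation in (\ref{e:chi}). It follows that $\chi_y$ is the sum of all
$w\in y\hW$ with $\ell(w)\le\ell(y)$. At large $q$ the product of elements of lengths $r$
and $r'$ contains each length from $|r-r'|$ to $r+r'$ once. This is the
$\mathfrak{osp}(1|2)$ rule of \cite{FM}.

(ii) For any $\g$, write $c=\sum_{i\ge0}a_i^\vee\alpha_i^\vee$. Then
\[
\chi_{s_0}=h^\vee-1+\sum_{i\ge0}a_i^\vee s_i .
\]
For $\mathfrak{sl}_3$ one also finds
$\chi_{s_1s_0}=1+s_0+s_1+s_2+s_1s_0+s_2s_1+s_0s_2$; compare \cite{FGP}.

(iii) For $\mathfrak{sl}_3$ at $k=-3/2$ the basis of $\F$ consists of the three invertible
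elements $1,J,J^2$ of the form $\pi[0]$, and $X=[s_0\cdot0]$. By (ii),
$X^2=2X+1+J+J^2$. This is the representation ring of $A_4$. Its centralizers have orders
$12,4,3,3$, which gives the value of $r_g(0)$ stated in the Introduction.

(iv) For $G_2$ at $k=-5/3$, with $\alpha_1$ long, the basis is $1$, $X=[s_0\cdot0]$,
$Y=[s_1s_0\cdot0]$. From (ii) and associativity,
\[
X^2=1+2X+2Y,\qquad XY=2X+Y,\qquad Y^2=1+X+Y .
\]

\end{document}
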